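\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A_f}\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}
\newcommand{\sK}{\mathsf K}\newcommand{\sM}{\mathsf M}\newcommand{\sP}{\mathsf P}\newcommand{\sN}{\mathsf N}
\newcommand{\bM}{\mathbf M}\newcommand{\bL}{\mathbf L}\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}\newtheorem{prop}[thm]{Proposition}
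\theoremstyle{definition}\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{Families in arbitrary Shimura varieties and large Galois images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of a Shimura variety over a number field determines an adelic Galois representation. We show that in a family with Zariski dense monodromy in any adjoint Shimura variety, almost all members have Galois image of uniformly bounded index in that of the family. In particular, Galois generic closed points exist on every adjoint Shimura variety. This was known in abelian type, through Faltings' isogeny theorem. For the remaining types, which include $E_6$ and $E_7$, we prove an open image theorem that is polynomial in the height and uses no abelian varieties.
\end{abstract}
\maketitle

\section{Introduction}

Fix a Shimura datum $(G,X)$ with $G\neq 1$ adjoint, and a neat compact open subgroup $\sK\subseteq G(\Af)$. Let $S$ be the Shimura variety of level $\sK$, over a number field $K\subseteq\CC$ containing the reflex field. The varieties of deeper level form a pro-\'etale cover of $S$ with group $\sK$. A morphism $\varphi\colon V\to S$, with $V$ smooth and geometrically connected over $K$, therefore gives a representation
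\[
\rho\colon \pi_1(V)\to \sK .
\]
At a closed point $x$ of $V$ it specializes to $\rho_x\colon \Gal_{k(x)}\to\rho(\pi_1(V))$. For $G=\operatorname{PGSp}_{2g}$ this is the action on the torsion of an abelian variety, modulo scalars. For factors of type $E_6$ or $E_7$, and for some of type $D$, no abelian variety is available.

We say that $\varphi$ has \emph{dense monodromy} if the fundamental group of $V(\CC)$ has Zariski dense image in $G(\QQ)$. This holds if $V$ dominates a component of $S$. For $\QQ$-simple $G$, it holds whenever $\varphi(V)$ has positive dimension and lies in no proper special subvariety \cite{And}. Densities in $\PP^n(K)$ are taken with respect to the absolute height $H$.

\begin{thm}\label{T:main}
Let $(G,X)$ be any adjoint Shimura datum and suppose that $\varphi\colon V\to S$ has dense monodromy. Let $V\to U$ be finite \'etale of degree $d$, with $U$ open in $\PP^n_K$. Then there is a constant $C$ such that, for all $u\in U(K)$ in a set of density $1$, the fiber over $u$ is a single closed point $x$ and
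\[
[\rho(\pi_1(V)):\rho_x(\Gal_{k(x)})]\leq C.
\]
\end{thm}

One may take for $C$ the product of $d$ and the order of the image of $\pi_1(V_{\Qbar})$ in the abelianization of $\rho(\pi_1(V))$. Hilbert's irreducibility theorem controls any finite set of primes $\ell$. The difficulty is to control all $\ell$ at one point.

\subsection{General base}
A dense open part of any $V$ is finite \'etale over some $U$, and shrinking $V$ does not change $\rho(\pi_1(V))$. So Theorem~\ref{T:main} gives the following.

\begin{thm}\label{T:general}
If $\varphi\colon V\to S$ has dense monodromy, there are $d$ and $C$ such that the closed points $x$ with $[k(x):K]\le d$ and $[\rho(\pi_1(V)):\rho_x(\Gal_{k(x)})]\leq C$ are Zariski dense in $V$.
\end{thm}

When $V$ is a component of $S$, a point for which this index is finite is called \emph{Galois generic} \cite{Pin,CK}.

\begin{cor}\label{C:generic}
On every adjoint Shimura variety, the Galois generic closed points of some bounded degree are Zariski dense.
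\end{cor}

\subsection{An open image theorem}
We say that $G$ has \emph{type $DE$} if every simple factor of $G_\CC$ has type $D_n$ ($n\geq4$), $E_6$ or $E_7$. Every simple adjoint datum that is not of abelian type has type $DE$.

The main new ingredient is the next theorem. It concerns points that are congruent to two \emph{generic} special points. This is a condition on Frobenius tori (Definition~\ref{D:generic}), and most points of a family satisfy it. Let $h\geq1$ be a logarithmic height on $S$ coming from a projective embedding.

\begin{thm}\label{T:effective}
Suppose that $G$ has type $DE$. Fix special points $y_1,y_2\in S(\Qbar)$, good primes $p_1,p_2$, and $d\geq 1$. There is a constant $C$ with the following property. Let $w_i\mid p_i$ be places of $\Qbar$ such that $(y_1,w_1)$ is generic over $\QQ$ and $(y_2,w_2)$ is generic over the splitting field of the torus of $y_1$. Let $x\in S(\Qbar)$ have degree at most $d$ and be congruent to $y_i$ at $w_i$ for $i=1,2$. Then
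\[
\bar\rho_{x,\ell}(\Gal_{k(x)})\supseteq G(\FF_\ell)'\qquad\text{for all primes }\ell\geq C\,h(x)^C .
\]
\end{thm}

\subsection{Some earlier results}
Zywina \cite{Zyw} proved the analogues of Theorems~\ref{T:main} and~\ref{T:general} for abelian schemes. His treatment of large primes rests on the isogeny estimates of Masser and W\"ustholz; for the prototype of Theorem~\ref{T:effective}, see \cite{MW}. We use his theorem for the factors of type $A$, $B$ and $C$. We also use his sieve for primes of moderate size, and we follow his passage from individual primes to the adelic image.

Cadoret and Kret \cite{CK} proved Corollary~\ref{C:generic} in abelian type, again by way of isogeny theorems. Outside abelian type, Klevdal and Patrikis \cite{KP} showed that the $\rho_{x,\ell}$ form a compatible system, and observed that many have Zariski dense image for at least some $\ell$. We know of no proof in the literature that a single closed point of such a variety has open adelic image. Our arguments depend on \cite{KP} and on the integral models and canonical lifts of Bakker, Shankar and Tsimerman \cite{BST}.

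Two limitations should be stated. In abelian type, \cite{CK} shows that every point that is generic for one prime is Galois generic; we do not prove this, since we need places of ordinary reduction. Also, \cite{Zyw} has no hypothesis on the monodromy, and ours excludes constant factors.

\subsection{Overview}
If Theorem~\ref{T:effective} fails at $\ell$, the image modulo $\ell$ essentially lies in a proper subgroup $H$ of maximal rank. Relative to $y_1$, the reductive part of $H$ is defined over a totally real field $E$. We map $S$ to the Shimura variety of a restriction of scalars from $E$, and use $H$ to build a Galois stable set $\Xi$ of Hecke operators there.

The translates $y_1\Xi$ lie on a special subvariety whose degree is smaller than their number by a factor $\ell$. So they impose few conditions on modular forms. The translates $y_2\Xi$ are far apart in the complex topology, so they impose many. In \S\ref{S:transfer} we show that a congruence between two points makes these numbers of conditions comparable, up to a power of $\log\ell+h(x)$. Passing from $y_1$ to $x$ to $y_2$ bounds $\ell$; see \S\ref{S:effective}. The required modular forms of small height are constructed in \S\ref{S:forms}. In \S\ref{S:ordinary} we produce the congruences, and \S\ref{S:main} concludes.

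The comparison in \S\ref{S:transfer} is a form of the $p$-adic determinant method \cite{HB}, which Ellenberg, Lawrence and Venkatesh \cite{ELV} also combine with \'etale towers. Enlarging a Shimura variety by a totally real field is a classical device of Piatetski-Shapiro. Xie and Yang \cite{XY} pass from finite fields to Faltings' theorem by a different route, the equidistribution of torsion points.

\subsection{Notation}
We write $\Gamma'$ for the closed commutator subgroup of $\Gamma$, and $\bar\rho_{x,\ell}$ for the reduction of $\rho_x$ modulo $\ell$. Gothic letters denote Lie algebras. Groups are given integral models by lattices in their Lie algebras. For a large prime $\ell$, all the fixed reductive groups have good reduction, all the fixed fields are unramified, and $\sK=G(\ZZ_\ell)\times\sK^\ell$. The letter $C$ denotes a constant that may change from line to line and depends only on the data that have been fixed.

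\section{Special points and reduction}\label{S:special}

Until the end of \S\ref{S:ordinary}, $G$ has type $DE$. Points of the full tower over $S$ are written $[h,g]$ with $h\in X$ and $g\in G(\Af)$. A lift $\tilde x$ of a point $x$ defines $\rho_x$ by $\sigma\tilde x=\tilde x\rho_x(\sigma)$.

Spread $S$ out to a smooth scheme $\mathcal S$ over $\OO_K[1/N]$. For sufficiently divisible $N$, the following hold at all $p\nmid N$. We call these primes \emph{good}.
\begin{itemize}
\item[(M1)] We have $\sK=\sK_p\sK^p$. The covers of $S$ whose level contains $\sK_p$ extend to finite \'etale covers of $\mathcal S\otimes\ZZ_{(p)}$. See \cite{KP} and \cite[Theorem~1.3 and \S1.3]{BST}.
\item[(M2)] An ordinary point of $\mathcal S(\FF_{p^f})$ lifts to a special point in $\mathcal S(W(\FF_{p^f}))$ \cite[Theorem~1.5]{BST}. Here \emph{ordinary} means that the Newton and Hodge polygons of the crystal attached to $\mf g$ coincide.
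\end{itemize}
In \S\ref{S:ordinary} we also need the construction of these crystals; see the appendix of Esnault and Groechenig to \cite{PST}, together with \cite{DLLZ,BST}.
\begin{itemize}
\item[(M3)] Fix finitely many representations of $G$ over a number field. For large completely split $p$, the associated filtered bundles with connection, canonically extended to a toroidal compactification, underlie logarithmic Fontaine--Laffaille modules. This is compatible with tensor operations and direct summands.
\end{itemize}

Let $w$ be a place of $\Qbar$ over a good prime $p$. Two points of $S(\Qbar)$ are \emph{congruent at $w$} if they are $w$-integral with the same reduction. Two lifts are congruent if this holds on all the covers in (M1). Given congruent points, any lift of one is congruent to some lift of the other. For congruent lifts, the two representations agree away from $p$ on the decomposition group at $w$.

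\begin{lemma}\label{L:reciprocity}
Let $\tilde y=[h,g]$ be special, with Mumford--Tate torus $T$. Let $K'\supseteq k(y)$ be a number field splitting $T$. Then $g\rho_y(\Gal_{K'})g^{-1}\subseteq T(\Af)$. Away from $p$, a Frobenius element at $w$ maps to an element $\pi\in T(\QQ)$.
\end{lemma}
\begin{proof}
The reciprocity law gives $\sigma\tilde y=[h,tg]$ with $t\in T(\Af)$, and $t\in T(\QQ_p)$ for a Frobenius element. So $g\rho_y(\sigma)g^{-1}=\gamma t$, where $\gamma$ is a rational point of the centralizer $Z$ of $T$. The image of $\gamma$ in $Z/T$ lies in a compact subgroup at every place. It thus has finite order, and it is trivial because $\sK$ is neat.
\end{proof}

\begin{definition}\label{D:generic}
The pair $(y,w)$ is \emph{generic over} a number field $F_0$ if $T$ is a maximal torus of $G$, the powers of $\pi$ are Zariski dense in $T$, and the image of $\Gal_{F_0}$ in $\operatorname{Aut}X^*(T)$ contains the Weyl group.
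\end{definition}

\section{Modular forms in a tower}\label{S:forms}

Fix an adjoint Shimura datum $(G^*,X^*)$ of type $DE$. In \S\S\ref{S:forms}--\ref{S:effective} we put $n=\dim X^*$. Fix a large prime $q$ at which $G^*$ is split, and a level away from $q$. For $j\geq1$, let $\sK_j^*$ be its product with the principal congruence subgroup of level $q^j$. Let $S_j$ be the corresponding Shimura variety over $\Qbar$.

The Baily--Borel boundary has codimension at least $2$. The canonical bundle $\omega$ extends to an ample bundle on the Baily--Borel compactification $\bar S_j$. Its pullback to a smooth toroidal compactification is the log canonical bundle \cite[Proposition~3.4]{Mum}. In particular, every section of $\omega^k$ on $S_j$ is a logarithmic pluricanonical form. Fix a high power $\LL=\omega^{k_0}$, and call a section of $\LL^k$ a \emph{form of degree $k$}. We may assume that the forms of degree $1$ on $S_2$ generate those of higher degree, and that $\LL$ is very ample on $\bar S_1$ and $\bar S_2$. We may also assume that the cusp forms of degree $1$ have no common zero on $S_1$.

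The group $G^*(\Af)$ acts on the forms of all levels by $(gf)(z)=f(zg)$. For a finite set $Z\subseteq S_j(\Qbar)$, define
\[
r(Z,k):=\operatorname{rank}\big(H^0(S_j,\LL^k)\to \LL^k|_Z\big).
\]
This is nondecreasing in $k$. No constant in this section depends on $j$ or $Z$.

Choose forms $f_0,\dots,f_n$ of degree $1$ with no common zero on $\bar S_2$. For a place $w$ of $\Qbar$ and a form $f$ of degree $k$ on a cover of $S_2$, let $\|f\|_w$ be the supremum of $|f|_w/\max_i|f_i|_w^k$ over the $\CC_w$-points.

\begin{lemma}\label{L:norms}
Fix a cusp form $f$ on $S_2$. There are $C$ and an integer $c_0\geq1$ with the following property. Let $g\in G^*(\Af)$, and suppose that $g\sK_2^*g^{-1}$ contains an open normal subgroup of $\sK_2^*$ of index $\delta$. Then $\|gf\|_w\leq C$ for infinite $w$, and $\|gf\|_w\leq|c_0\delta|_w^{-C}$ for finite $w$.
\end{lemma}
\begin{proof}
The finitely many conjugates of $S_2$ are Shimura varieties \cite{Mil}, and finite \'etale maps preserve the Petersson metric on $\omega$. Cusp forms have bounded Petersson norm. By the Schwarz lemma on punctured polydiscs, local generators of the log canonical bundle have Petersson norm bounded below. This settles the infinite places.

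Now let $w\mid p$; the argument is in the spirit of \cite{Tem}. Let $k$ be the degree of $f$ and put $t_i=f_i/f_0$. The form $gf$ is integral over $\Qbar[f_0,\dots,f_n]$. By considering its characteristic polynomial, it suffices to bound $|gf/f_0^k|$ for each extension of the Gauss absolute value of $\Qbar(t_1,\dots,t_n)$. On each component of the cover of degree $\delta$, this function lies in a Galois extension $\mathcal F$ of $\Qbar(t)$. Its degree $\Delta$ divides $d_0!\,\delta^{d_0}$, with $d_0$ fixed. We claim that for $\partial=t_i\,\partial/\partial t_i$,
\begin{equation}\label{E:derivation}
|\partial s/s|\leq|\Delta|^{-3}\qquad(s\in\mathcal F^\times).
\end{equation}

Descend to a number field and complete. We obtain an extension $\OO'/\OO$ of discrete valuation rings, of degree $\Delta_0\mid\Delta$, with uniformizers $\varpi'$ and $\varpi$. Here $\partial\OO\subseteq\OO$ and $\partial\varpi=0$. If $p\nmid\Delta$, the extension is unramified followed by tame Kummer, and (\ref{E:derivation}) is immediate. Suppose that $p\mid\Delta$. The element $(\varpi\Delta_0)^{-1}$ has nonintegral trace, so $\varpi\Delta_0$ lies in the different $\mf d$. Present $\OO'$ as a complete intersection over $\OO$. The Jacobian determinant generates $\mf d$, so differentiating the equations gives $\mf d\,\partial\OO'\subseteq\OO'$. Writing $s$ as a unit times a power of $\varpi'$, we get $|\partial s/s|\le|\varpi'\varpi\Delta|^{-1}\leq|\Delta|^{-3}$.

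On a normal crossings compactification of $S_2$, choose finitely many expressions
\[
f=b_\alpha\,(d\log s_{\alpha1}\wedge\dots\wedge d\log s_{\alpha n})^{kk_0}
\]
such that some $b_\alpha$ is regular at each point. Work on a component where $f\ne0$. Every valuation ring over $\Qbar$ contains some $b_\alpha$, so $1$ is a polynomial without constant term in the $1/b_\alpha$. Hence, for a suitable $c_0$, we have $\min_\alpha|b_\alpha|\leq|c_0|_w^{-1}$ for every absolute value extending any $w$. Pull the best expression back by $z\mapsto zg$ and apply (\ref{E:derivation}). This bounds the ratio of $gf$ to $(d\log t_1\wedge\dots\wedge d\log t_n)^{kk_0}$ by $|c_0\Delta|^{-C}$. The ratio of the latter form to $f_0^k$ is a fixed function, and is absorbed by enlarging $c_0$.
\end{proof}

Choose finitely many minuscule cocharacters $\mu$ of $G^*$ over $\ZZ_q$ whose nonpositive weight spaces in $\mf g^*/q$ have zero intersection. One can take conjugates of a $\mu$ that is nontrivial in each factor, since the intersection is then an ideal inside a parabolic subalgebra. Let $\mathcal A$ be the set of the elements $\mu(q)$.

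Let $c$ be a large integer, fixed in the next proof, and let $u_1,u_2,\dots$ be a basis of the cusp forms of degree $c$ on $S_2$. A \emph{monomial of length $k$} on $S_j$ is a product of $k$ forms $a^iu_\alpha$ with $a\in\mathcal A$ and $0\leq i\leq j-2$.

\begin{lemma}\label{L:monomials}
For $j\geq2$ and $k\geq1$, there is a $k'\leq C(k+j)$ such that the restrictions to $Z$ of the monomials of length $k'$ span a space of dimension at least $r(Z,k)$.
\end{lemma}
\begin{proof}
Let $F_0$ be a cusp form of degree $1$ on $S_1$. Over the affine locus $F_0\ne0$, the characteristic function of the diagonal in $S_2\times_{S_1}S_2$ is regular. Clearing denominators, for large $c$ we find forms $u_\alpha^*$ of degree $c$ on $S_2$ such that, for $z$ and $z'$ in one fiber,
\begin{equation}\label{E:dual}
\sum_\alpha u_\alpha(z)u_\alpha^*(z')=\begin{cases}F(z)&z=z',\\0&z\ne z',\end{cases}
\end{equation}
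where $F=F_0^{2c}$. Fix a $c$ that works for finitely many $F_0$ with no common zero. Linear combinations then give (\ref{E:dual}) with $F$ nonzero on any prescribed finite set.

Take $\kappa\in\sK_i^*$ with $i\geq2$. By the choice of $\mathcal A$, the elements $a^{1-i}\kappa a^{i-1}$ lie in $\sK^*_1$, and they all lie in $\sK_2^*$ exactly when $\kappa\in\sK^*_{i+1}$. Translate (\ref{E:dual}) by $a^{i-1}$ and multiply over $a\in\mathcal A$. This gives an identity of the same shape for $S_{i+1}\to S_i$, with terms $\mathbf u_\beta$, $\mathbf u_\beta^*$ and $\mathbf F$, where the $\mathbf u_\beta$ are monomials. So for any form $f$ on $S_{i+1}$,
\[
\mathbf Ff=\sum_\beta\mathbf u_\beta\Tr_{S_{i+1}/S_i}(\mathbf u^*_\beta f).
\]
Iterate from $S_j$ down to $S_2$. The coefficients are then forms on $S_2$ of a degree $k_1\leq k+Cj$. After multiplication by $F_0^{(c-1)k_1}$ they become polynomials of degree $k_1$ in the $u_\alpha$. Choosing $F$ and $F_0$ suitably, we get a single form, nowhere zero on $Z$, that multiplies $H^0(S_j,\LL^k)$ into the span of the monomials of some length $k'\leq C(k+j)$.
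\end{proof}

\begin{lemma}\label{L:jets}
Vanishing to order $T$ at all points of $Z$ imposes at most $T^nr(Z,k+CT)$ conditions on $H^0(S_j,\LL^k)$.
\end{lemma}
\begin{proof}
Fix $c_1$ such that the tangent bundle of $S_1$ twisted by $\LL^{c_1}$ is globally generated. Choose sections $D_1,\dots,D_n$ of it that form a basis at each point of $Z$, and a form $F_0$ of degree $1$ that is nowhere zero on $Z$. The operators $f\mapsto F_0^{k+1}D_i(f/F_0^k)$ send forms of degree $k$ to forms of degree $k+c_1+1$. A form vanishes to order $T$ on $Z$ if its images under the ordered products of fewer than $T$ of these operators vanish on $Z$.
\end{proof}

Give $X^*$ an invariant metric; points on different components are at infinite distance.

\begin{lemma}\label{L:separated}
There is a $k_*$ such that $r(Z,k_*)=|Z|$ whenever distinct points of the preimage of $Z$ in $X^*\times G^*(\Af)/\sK_j^*$ are at distance at least $1$.
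\end{lemma}
\begin{proof}
Let $\kappa(z,z')\le1$ be the absolute value of the normalized Bergman kernel of a component of $X^*$. It is at most some $\kappa_0<1$ at distance at least $1$. The kernel is square integrable, so the mean value inequality on disjoint balls gives $\sum_{z'}\kappa(z,z')^2\leq C$ over any $1$-separated set. Hence $\sum_{z'\neq z}\kappa(z,z')^{k_0k_*}<1$ for large $k_*$. Form the Poincar\'e series of the $k_0k_*$-th power of the kernel at each point of $Z$. Their normalized matrix of values on $Z$ is diagonally dominant, and they are algebraic by Koecher's principle.
\end{proof}

\section{Comparing congruent points}\label{S:transfer}

Keep the notation of \S\ref{S:forms}. Fix a morphism of Shimura data $\iota\colon(G,X)\to(G^*,X^*)$ and a good prime $p\neq q$ with $\iota(\sK_p)\subseteq\sK_2^*$. Fix also a point $y\in S(\Qbar)$ and integers $b,d\geq1$.

Let $\ell$ be a large prime. A set $\Xi\subseteq G^*(\Af)$ is \emph{admissible} if every $\xi\in\Xi$ lies in $\sK_2^*$ away from $\ell$, and $\ell^b\Ad(\xi_\ell)^{\pm1}$ is integral.

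\begin{prop}\label{P:transfer}
Let $x_1,x_2\in S(K')$, with $[K':\QQ]\leq d$, be congruent to $y$ at a place $w\mid p$. Choose congruent lifts $\tilde x_1$ and $\tilde x_2$. Let $\Xi$ be admissible and stable under left multiplication by $\iota\rho_{x_2}(\Gal_{K'})$. For $j\geq2$, let $Z_i$ be the image of $\iota(\tilde x_i)\Xi$ in $S_j$. Then for each $k\geq1$ there is a $T\leq C(k+j)(j+\log\ell+h(x_2))$ such that
\[
r(Z_2,k)\leq2T^n\,r(Z_1,T).
\]
\end{prop}

\begin{proof}
Enlarge $K'$ by a bounded degree so that $\iota$, the Hecke action and the forms $f_i$ and $u_\alpha$ are defined over it, and so that $\iota\rho_{x_2}(\Gal_{K'})\subseteq\sK_2^*$. The image $z$ of $\iota(\tilde x_2)$ in $S_2$ is then a $K'$-point. Choose a $K'$-basis of $\LL_z$.

Take $k'$ from Lemma~\ref{L:monomials}, and consider the matrix of algebraic numbers
\[
A=\big((\xi f)(\iota\tilde x_2)\big)_{f,\xi},
\]
where $f$ runs over the monomials of length $k'$ and $\xi$ over $\Xi\sK_j^*/\sK_j^*$. It has a nonzero minor $\Delta$ of size $R:=r(Z_2,k)$. The group $\Gal_{K'}$ permutes the columns, so the conjugates of $\Delta$ over $K'$ are, up to sign, minors of $A$.

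Each $\xi f$ is a product of $k'$ translates of the $u_\alpha$. Lemma~\ref{L:norms} applies to all of these with the principal congruence subgroup of level $\ell^{2b}q^j$ in $\sK_2^*$. Both its index $\delta$ and the number of columns are at most $(\ell q^j)^C$.

Take $T_0\geq1$, and suppose that vanishing to order $T_0$ on $Z_1$ imposes at most $R/2$ conditions on the span of the monomials. We show that all minors of size $R$ are then small at $w$.

Choose coordinates centered at $y$ on its residue disc. The points $x_i$ lie within a fixed radius $\theta^2<1$, because their degrees are bounded. Let $\mathbb B$ be the closed polydisc of radius $\theta$ over $\CC_w$. By (M1), $\mathbb B$ lifts to the tower away from $p$, and one lift passes through both $\tilde x_1$ and $\tilde x_2$. There are only finitely many possibilities for the resulting map $\mathbb B\to S_2$. Trivialize the pullback of $\LL$, so that $\max_i|f_i|$ is bounded above and below on $\mathbb B$.

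The $\xi f$ become analytic functions on $\mathbb B$ bounded by $B=(C|c_0\delta|_w^{-C})^{k'}$. Expand them at $x_1$ and evaluate at $x_2$. This gives $A=A_0+A_1$, where $A_0$ collects the terms of order less than $T_0$. By assumption $A_0$ has rank at most $R/2$. Its entries are at most $B$, and those of $A_1$ are at most $B\theta^{T_0}$. By multilinearity, every minor of size $R$ is at most $B^R\theta^{T_0R/2}$.

This bounds $\Delta$ at every place conjugate to $w$ over $K'$. At the other places use Lemma~\ref{L:norms}. The height of $(f_0(z):\dots:f_n(z))$ is at most $Ch(x_2)$, so the product formula gives
\[
0\leq\log R+Ck'\big(j+\log\ell+h(x_2)\big)+\frac{T_0\log\theta}{2[K':\QQ]}.
\]
This is false when $T_0$ is a suitable multiple of $(k+j)(j+\log\ell+h(x_2))$. For that $T_0$ our supposition fails, and Lemma~\ref{L:jets} gives $R\leq2T_0^n\,r(Z_1,ck'+CT_0)$.
\end{proof}

\section{Proof of Theorem~\ref{T:effective}}\label{S:effective}

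Fix a lift $\tilde y_1=[h_1,g_1]$ in which $g_1$ has only finitely many nontrivial components. Choose $\tilde x$ congruent to $\tilde y_1$ at $w_1$, and then $\tilde y_2=[h_2,g_2]$ congruent to $\tilde x$ at $w_2$. Here $h_2$ is fixed and $g_2$ lies in a fixed coset of $\sK$.

Let $T_i$ be the Mumford--Tate torus of $h_i$ and let $F_i$ be its splitting field. Since $T_1(\RR)$ is compact, complex conjugation acts as $-1$ on $X^*(T_1)$. So $F_1$ is a CM field; let $F$ be its totally real subfield. The absolutely simple factors of $G$ are defined over $F$. So is every reductive subgroup of $G_{\Qbar}$ that is connected and contains $T_1$.

Take a large prime $\ell$, and assume that $\bar\rho_{x,\ell}(\Gal_{k(x)})\not\supseteq G(\FF_\ell)'$.

\subsection{A subgroup of maximal rank}
Let $K'$ be generated by $F_1F_2$ and the fields of definition of $x$, $y_1$ and $y_2$. Put $\Gamma=\bar\rho_{x,\ell}(\Gal_{K'})$, and let $\bar T_i$ be the reduction of $g_{i,\ell}^{-1}T_ig_{i,\ell}$. By Lemma~\ref{L:reciprocity}, Frobenius at $w_i$ gives an element $\pi_i\in\Gamma\cap\bar T_i$. It comes from one of finitely many elements of $T_i(\QQ)$ with Zariski dense powers. So for any fixed $J$ and all large $\ell$, the roots take distinct values different from $1$ on $\pi_i^J$.

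\begin{lemma}\label{L:nori}
A proper connected subgroup of $G_{\FF_\ell}$ contains $\bar T_1$, $\bar T_2$ and a subgroup of bounded index in $\Gamma$.
\end{lemma}
\begin{proof}
Let $\Gamma^+$ be generated by the elements of order $\ell$ in $\Gamma$, and let $\mf n$ be spanned by their logarithms. By \cite[Theorems~A--C]{Nor}, $\mf n$ is a Lie algebra and $\mf n\neq\mf g$. Moreover, there is a normal subgroup $\Gamma_0\supseteq\Gamma^+$ of bounded index with $\Gamma_0/\Gamma^+$ abelian.

Since $\mf n$ is stable under $\pi_1$, it is a sum of root spaces and a subspace of $\bar{\mf t}_1$. So $\mf h=\bar{\mf t}_1+\mf n$ is a proper subalgebra. The group $\Gamma_0$ acts on $N_{\mf g}(\mf n)/\mf n$ through $\Gamma_0/\Gamma^+$. The subspace $\mf h/\mf n$ is the fixed space of a bounded power of $\pi_1$ lying in $\Gamma_0$. Hence $\Gamma_0$ normalizes $\mf h$.

The neutral component of $N_G(\mf h)$ has Lie algebra $\mf h$ and contains $\bar T_1$. Its index divides the order of the Weyl group. It therefore contains a regular power of $\pi_2$, and so a maximal torus through that element. This torus must be $\bar T_2$.
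\end{proof}

Fix a prime $\lambda$ of $F$ over $\ell$. Over $\FF_\lambda$, the subgroup of Lemma~\ref{L:nori} is the product of its projections to the simple factors. Choose an absolutely simple factor $M$ of $G_F$ in which the projection is proper. From now on, $T_i$ and $\bar T_i$ denote the images in $M$.

\begin{lemma}\label{L:H}
This projection lies in a proper subgroup $H\subset M_{\FF_\lambda}$ that is the reduction of a group $L\ltimes R_u$ over $\OO_\lambda$. Here $L\supseteq T_1$ is connected reductive and defined over $F$, and $R_u$ is a product of root groups. Moreover, $L$ has a cocharacter $\nu$ over $\OO_\lambda$ whose weights lie in $[-2,2]$ on $\mf m$, are nonnegative on $\mf r_u$, and include $2$ on $\mf l$.
\end{lemma}
\begin{proof}
Let $\Psi$ be the set of roots of the projection with respect to $\bar T_1$.

Suppose that $\Psi=-\Psi$. If $\Psi$ is empty, replace it by a pair $\{\pm\alpha\}$. Let $L$ have roots $\Psi$, and let $R_u=1$. For $\alpha\in\Psi$, the subgroup of rank one with roots $\pm\alpha$ is defined over $F$ and splits over $\OO_\lambda$. Take for $\nu$ the coroot of a split torus in it.

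Otherwise, Frobenius at $\lambda$ preserves $\Psi$ and acts as $\pm1$, so $T_1$ is split at $\lambda$. The projection is not reductive, so it lies in a maximal parabolic subgroup $H$, attached to a simple root $\alpha_i$. Let $L$ be the Levi factor containing $T_1$. If there is a minuscule fundamental coweight $\omega_j^\vee$ with $j\neq i$, take $\nu=2\omega_j^\vee$. The only remaining case is $E_7$ with $i=7$, in Bourbaki's numbering. There we take $\nu=\omega_2^\vee$, since $\alpha_2$ has coefficient $2$ in the highest roots of both $E_7$ and $E_6$.
\end{proof}

There are finitely many possibilities for $M$ and $L$, so we may regard them as fixed.

\subsection{The Hecke operators}
Fix a totally real multiquadratic field $E_0$, linearly disjoint from $F_1F_2$, of degree
\[
e>4[FF_2:\QQ]+2.
\]
Put $E=FE_0$, $\bM=\Res_{E/\QQ}M$ and $\bL=\Res_{E/\QQ}L$. By genericity, $\Gal_E$ induces at least the Weyl group on $X^*(T_2)$. Since $M$ is simply laced, $\Gal_E$ is transitive on the roots.

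The natural map $G\to\bM$ makes $\bM$ part of an adjoint Shimura datum. We omit this map from the notation. We apply \S\ref{S:forms} and \S\ref{S:transfer} to $G^*=\bM^4$ and the diagonal map $\iota$, with a fixed large split prime $q$. The levels are $\sK_j^*=\sM_j^4$, where $\sM_j$ contains the image of $\sK$ away from $q$.

Choose one prime $\lambda_0$ of $E$ over $\lambda$. Its relative degree is at most $2$. Write $\OO=\OO_{\lambda_0}$, let $\mf m=\bigoplus\mf m_i$ be the grading by $\nu$ over $\OO$, and put
\[
\Lambda=\ell\mf m_{-2}\oplus\ell\mf m_{-1}\oplus\mf m_0\oplus\mf m_1\oplus\ell^{-1}\mf m_2 .
\]
This lattice is closed under brackets and contains $\ell\mf m$, $\mf r_u$ and $\ell^{-1}\mf l_2$. Its stabilizer $P\subseteq M(E_{\lambda_0})$ therefore contains their exponentials. This has two consequences. First, the preimage of $H$ in $M(\OO)$ lies in $L(\OO)P$, so it stabilizes $L(\OO)P$ on the left. Second, the elements $\exp(tY/\ell)$, with $Y\in\mf l_2$ primitive and $0\leq t<\ell$, show that
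\begin{equation}\label{E:gain}
[L(E_{\lambda_0})\cap P:L(\OO)\cap P]\geq\ell .
\end{equation}

Define a compact open subgroup $\sP\subseteq\bM(\Af)$ as follows. At $\lambda_0$ it is $P$. At the other primes of $E$ over $\lambda$ it is the preimage of $H$. Everywhere else it agrees with $\sM_2$. Put
\[
\Omega=L(\OO)\,\sP .
\]
After an extension of $K'$ of bounded degree, $\Omega$ is stable on the left under both $\rho_x(\Gal_{K'})$ and $\rho_{y_2}(\Gal_{K'})$. For the second group we use Lemma~\ref{L:reciprocity} and $\bar T_2\subseteq H$.

Choose three Borel subgroups of $\bM_{\FF_\ell}$ with trivial intersection. For example, take $B$, an opposite $B^-$, and the conjugate of $B^-$ by a regular unipotent element of $B$. For each one, lift the sum of its positive coroots to $\ZZ_\ell$ and evaluate at $\ell^{-1}$. This gives $a_1,a_2,a_3\in\bM(\QQ_\ell)$. With $a_0=1$, the group
\[
\sN=\bigcap_{i=0}^3a_i\sM_ja_i^{-1}
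\]
is trivial modulo $\ell$, so $\sN\subseteq\sP$. We take $j=\lceil C_0\log\ell\rceil$, with $C_0$ chosen in Lemma~\ref{L:y2}.

The set $\Xi=\{(\xi a_0,\dots,\xi a_3):\xi\in\Omega\}$ is admissible for a fixed $b$. For $z\in\{y_1,x,y_2\}$, let $Z(z)$ be the image of $\iota(\tilde z)\Xi$ in $S_j$. Put $m=|\Omega/\sN|$.

\subsection{The two special points}

\begin{lemma}\label{L:y1}
We have $r(Z(y_1),k)\leq Ck^nm/\ell$ for all $k\geq1$.
\end{lemma}
\begin{proof}
All degrees are taken with respect to $\omega$ on Baily--Borel compactifications. The point $h_1$ factors through $\bL_\RR$; let $X_L$ be its $\bL(\RR)$-orbit. Put $\sP_L=\bL(\Af)\cap g_1\sP g_1^{-1}$. Let $Y$ be the image of
\[
\bL(\QQ)\backslash X_L\times\bL(\Af)/\sP_L\to\Sh_{\sP}(\bM),\qquad[h,l]\mapsto[h,lg_1].
\]
It is a closed subvariety, and it contains $\tilde y_1\Omega$ because $g_{1,\ell}=1$.

The levels are neat and the center of $\bL(\RR)$ is compact. So the degree of the source is a constant divided by $\vol(\sP_L)$. Normalize Haar measure so that the integral points have volume $1$ at almost all primes. Away from $\lambda_0$ the volume of $\sP_L$ is bounded below. At $\lambda_0$ it is at least $\ell/|\Omega/\sP|$, by (\ref{E:gain}). Hence $\deg Y\leq C|\Omega/\sP|/\ell$, and the preimage $Y'$ of $Y$ in $\Sh_\sN(\bM)$ has degree at most $Cm/\ell$.

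The map $\Sh_\sN(\bM)\to S_j$, $z\mapsto(za_i)_i$, sends $Y'$ onto a set containing $Z(y_1)$. It pulls $\LL$ back to $\omega^{4k_0}$, which is thus ample and base point free on the compactification. An irreducible projective variety of dimension $t$ and degree $D$ imposes at most $D+t$ conditions on hyperplanes. Apply this to the image of each component of $Y'$ under the system $|\LL^k|$.
\end{proof}

\begin{lemma}\label{L:y2}
If $C_0$ is large enough, then $r(Z(y_2),k_*)\geq m/C$.
\end{lemma}
\begin{proof}
Take $\xi,\xi'\in\Omega$. Two lifts of the corresponding points at distance less than $1$ give elements $\gamma_0,\dots,\gamma_3\in M(E)$ with
\[
\operatorname{dist}(\gamma_ih_2,h_2)<1,\qquad\gamma_ig_2\xi a_i\in g_2\xi'a_i\sM_j .
\]
The $\gamma_i$ lie in a fixed compact subset of $\bM(\RR)$. So the rational matrix $\Ad(\gamma_0^{-1}\gamma_i)$ has bounded entries. Its denominator is at most $\ell^C$, and it is congruent to $1$ modulo $q^j$. For large $C_0$ it must be $1$. Thus all the $\gamma_i$ equal one element $\gamma$, and
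\begin{equation}\label{E:collision}
\gamma g_2\xi\in g_2\xi'\sN .
\end{equation}
If $\xi\sN=\xi'\sN$, the same argument gives $\gamma=1$. We claim that only boundedly many $\gamma$ occur as $\xi$ and $\xi'$ vary. Granting this, each class in $\Omega/\sN$ is related by (\ref{E:collision}) to boundedly many others. We can then select $m/C$ unrelated classes and apply Lemma~\ref{L:separated}.

Fix a prime $\lambda_2$ of $FF_2$ over $\lambda$. The group $g_2Hg_2^{-1}$ contains the reduction of $T_2$. So its Lie algebra is the reduction modulo $\lambda_2$ of
\[
\mf h_2=\mf t_2\oplus\bigoplus_{\alpha\in\Psi_2}\mf m_\alpha
\]
for a proper subset $\Psi_2$ of the roots of $T_2$. Write $\Ad\gamma$ in a fixed basis adapted to $T_2$. Let $s\in EF_2$ be an entry of the block $\mf h_2\to\mf m/\mf h_2$.

The conjugates of $s$ are bounded, and so is its denominator away from $\ell$. By (\ref{E:collision}), we have $g_2^{-1}\gamma g_2\in L(\OO)\sP L(\OO)$. So $s$ has valuation at least $-2$ at the primes over $\lambda_0$, and these have total degree at most $2[FF_2:\QQ]$. It is integral at the other primes over $\ell$. It vanishes at those that lie over $\lambda_2$ but not over $\lambda_0$, and these have total degree at least $e-2$. By the choice of $e$, the norm of $s$ to $\QQ$ has positive $\ell$-adic valuation. Since $\ell$ is large, $s=0$.

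Thus $\gamma$ normalizes $\mf h_2$. As $\gamma$ is $E$-rational, it normalizes the $\Gal_E$-conjugates of $\mf h_2$ as well. By transitivity on the roots, their intersection is $\mf t_2$. So $\gamma$ normalizes $T_2$.

Two such $\gamma$ in one coset of $T_2$ differ by some $t\in T_2(E)$. For each root $\alpha$, the number $\alpha(t)\in EF_2$ has absolute value $1$ at all infinite places. Its valuations are bounded, and are zero outside a fixed finite set and the primes over $\ell$. By Kronecker's theorem there are boundedly many such numbers. This proves the claim.
\end{proof}

\subsection{End of the proof}
Put $B=\log\ell+h(x)$. Apply Proposition~\ref{P:transfer} at $w_1$ with $(x_1,x_2)=(y_1,x)$. With Lemma~\ref{L:y1}, it gives
\[
r(Z(x),k)\leq C(kB)^C\,m/\ell\qquad(k\geq1).
\]
Apply it again at $w_2$ with $(x_1,x_2)=(x,y_2)$ and $k=k_*$. With Lemma~\ref{L:y2}, it gives
\[
m/C\leq r(Z(y_2),k_*)\leq CB^C\,m/\ell .
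\]
So $\ell\leq C(\log\ell+h(x))^C$, and the theorem follows. \qed

\section{Generic reductions}\label{S:ordinary}

Fix $\varphi\colon V\to S$ and $V\to U\subseteq\PP^n_K$ as in Theorem~\ref{T:main}, with $G$ of type $DE$.

\begin{prop}\label{P:generic}
Take a number field $F_0$ and $\varepsilon>0$. There is a finite set of pairs $(y,p)$, with $y$ special and $p$ good, such that the following holds for all $u$ in a set of lower density at least $1-\varepsilon$. For each $x\in V(\Qbar)$ over $u$, there is a pair $(y,p)$ and a place $w\mid p$ such that $\varphi(x)$ is congruent to $y$ at $w$ and $(y,w)$ is generic over $F_0$.
\end{prop}

We need ordinary points over the prime field. Generic ordinarity is not enough, since the Hasse invariant has degree proportional to $p$. We use Stepanov's method.

\begin{lemma}\label{L:ordinary}
There are $\eta>0$ and a number field $K_1\supseteq K$ with the following property. For every large $p$ that splits completely in $K_1$ and every $v\mid p$, at least $\eta p^n$ points of $V(\FF_v)$ have ordinary image.
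\end{lemma}
\begin{proof}
Put $s=\dim X$. Let $R\subseteq\bigwedge^s\mf g$ be the irreducible representation over $\Qbar$ that contains the line $\operatorname{Fil}^s$. Let $\mathcal R$ be the associated bundle on $V$, of rank $r\geq2$. Take $K_1$ so that everything below is defined over it.

After shrinking $V$, Bertini's theorem fibers it into smooth connected affine curves $Y$ on which $\mathcal R$ is irreducible. We may assume that these have a simultaneous smooth compactification $\bar Y$, with boundary $D$ of degree $\delta$. We may also assume that a vector field $\partial$ generates the relative tangent bundle, and that $\mathcal R$ has a basis $e_1,\dots,e_r$ with $e_1$ spanning $\operatorname{Fil}^s$. Put $P_A=H^0(\bar Y,AD)$. Then $\nabla=\nabla_\partial$ maps $P_A^r$ to $P_{A+c}^r$, for a fixed $c$.

For large $B$, put $T=\lfloor B\delta r/(r-\frac12)\rfloor$. Then choose $A$ much larger than $B$. By Riemann--Roch,
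\begin{equation}\label{E:count}
r\dim P_B\dim P_A>T(r-1)\dim P_{A+B+cT}.
\end{equation}
By irreducibility, the derivatives $\nabla^ta$ of a nonzero $a\in P_A^r$ span the fiber of $\mathcal R$ at every point of $Y$. By the noetherian property, the derivatives with $t\leq t_0$ suffice, with $t_0$ independent of $Y$, of $a$ and of the point. This statement persists modulo large $p$.

Now let $Y$ be a fiber over $\FF_p$. By (M3), the Frobenius of $\mathcal R^\vee$, multiplied by $p^s$, reduces to a horizontal embedding of the Frobenius pullback of $\operatorname{gr}^{-s}\mathcal R^\vee$ as a line subbundle. So we have a nowhere zero horizontal section $\mathbf c$ of $\mathcal R^\vee$ on $Y$. Its poles along $D$ have order at most $c'p$, with $c'$ independent of $p$, $A$ and $B$.

Suppose that $\langle e_1,\mathbf c\rangle$ is nonzero at $z\in Y(\FF_p)$. Then the slope $-s$ occurs in $\mathcal R^\vee_z$, and hence in $\bigwedge^s\mf g$. So the slopes $-1$ and $1$ each occur $s$ times in $\mf g$, and $z$ is ordinary.

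By (\ref{E:count}), there is a nonzero $\sum f_i\otimes a_i\in P_B\otimes P_A^r$ over $\FF_p$ such that $\sum f_i\nabla^ta_i$ is a multiple of $e_1$ for all $t<T$. Put
\[
\Theta=\sum f_i^p\,\langle a_i,\mathbf c\rangle .
\]
We may assume that the $a_i$ are nonzero and that the $f_i$ have distinct orders at some rational point. Each $\langle a_i,\mathbf c\rangle$ has order at most $t_0<p$ there, so $\Theta\neq0$.

We have $\partial^t\Theta=\sum f_i^p\langle\nabla^ta_i,\mathbf c\rangle$, and $f_i(z)^p=f_i(z)$ for $z\in Y(\FF_p)$. So $\Theta$ vanishes to order $T$ at every rational point that is not ordinary. Counting poles, there are at most $(pB+c'p+A)\delta/T$ such points. This is at most $(1-\frac1{3r})p$ if $B$ was large enough and $p$ is large. The lemma follows from Weil's bound by summing over the fibers.
\end{proof}

\subsection{Proof of Proposition~\ref{P:generic}}
We may assume that $F_0$ is Galois and splits $G$. Let $W$ be the Weyl group, and let $n_1$ be the order of the automorphism group of the root system. Let $n_0$ be $n_1$ times a common multiple of the orders of the roots of unity of degree at most $n_1$.

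We detect $W$ as in \cite{JKZ}. Let $\ell$ be a large prime that splits in $F_0$, and take a conjugacy class of $W$. In each coset of $G(\FF_\ell)'$ in $G(\FF_\ell)$, a proportion at least $1/(2|W|)$ of the elements lie in a maximal torus of that type and have regular $n_0$-th power.

Assign many such primes to each class. By strong approximation \cite{Nor}, the geometric monodromy modulo their product contains $\prod G(\FF_\ell)'$. Chebotarev's theorem for $V_{\FF_v}$, with $p$ large, then shows that all but $\eta p^n/2$ points have the following property: for every class, Frobenius is such an element at one of the assigned primes. So at least $\eta p^n/2$ points of $V(\FF_v)$ have this property and are ordinary. Call them \emph{suitable}.

Suppose that $x$ reduces to a suitable point at a place $w\mid v$. By (M2), $\varphi(x)$ is congruent at $w$ to a special point $y$ that is rational over $K_v$. For each $v$, finitely many $y$ suffice. Let $T$ be a maximal torus containing the Mumford--Tate torus of $y$. The element $\pi$ of Lemma~\ref{L:reciprocity} may be taken to be a power of Frobenius with exponent dividing $n_1$.

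By the choice of $n_0$, no root takes a root of unity as its value on $\pi$. At the assigned primes, $T$ is the unramified torus containing Frobenius. So the image of $\Gal_{F_0}$ in $W$ meets every conjugacy class, and equals $W$ by Jordan's lemma. The Zariski closure of $\pi^\ZZ$ is therefore $W$-stable. It has infinite image in each simple factor, so it is $T$. Thus $(y,w)$ is generic over $F_0$.

For each large $p$ as in Lemma~\ref{L:ordinary}, a proportion at least $\eta/(3d)$ of $\PP^n(\FF_v)$ lies under a suitable point. Reductions of points of $\PP^n(K)$ at distinct primes are independent. So, using finitely many $v$, a set of $u$ of density at least $1-\varepsilon$ reduces to such a point at one of them. For $u$ outside a set of density $0$, the points over $u$ are all conjugate. Each of them then reduces to that suitable point at some $w$. \qed

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

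Now $G$ is any adjoint group as in the introduction.

\begin{prop}\label{P:modl}
There is a $b$ such that, for all $u$ in a set of density $1$ and $x$ over $u$, we have $\bar\rho_{x,\ell}(\Gal_{k(x)})\supseteq G(\FF_\ell)'$ for every $\ell\geq b$.
\end{prop}

\subsection{Proof of Proposition~\ref{P:modl}}
Write $G=G_1\times G_2$, where $G_1$ has type $DE$ and the factors of $G_2$ have type $A$, $B$ or $C$. For large $\ell$, the groups $G_1(\FF_\ell)'$ and $G_2(\FF_\ell)'$ are products of nonabelian simple groups, with no factor in common. By Goursat's lemma we may treat $G_1$ and $G_2$ separately.

Suppose that $G=G_2$. By \cite[2.3.10]{Del}, each simple factor is the adjoint datum of one of Hodge type. So there are a connected finite \'etale cover $V'\to V$ and an abelian scheme $A\to V'$ such that, for large $\ell$, the restriction of $\bar\rho_\ell$ to $\pi_1(V')$ factors through the representation on the torsion of $A$. Apply \cite[Theorem~1.1]{Zyw} to $\Res_{V'/U}A$. For $u$ in a set of density $1$, it bounds the index of $\bar\rho_{x,\ell}(\Gal_{k(x)})$ in $\bar\rho_\ell(\pi_1(V))$, independently of $u$ and $\ell$. The latter group contains $G(\FF_\ell)'$ by strong approximation. Since $G(\FF_\ell)'$ is generated by elements of order $\ell$, so does the former when $\ell$ is large.

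Suppose that $G=G_1$, and fix $\varepsilon>0$. Apply Proposition~\ref{P:generic} first with $F_0=\QQ$, and then with a field $F_0$ that splits the tori of all the special points obtained. Theorem~\ref{T:effective} then gives a constant $C_\varepsilon$ with the following property. For $u$ outside a set of upper density $2\varepsilon$ with $H(u)\leq B$, the required inclusion holds for all $\ell\geq C_\varepsilon(\log B)^{C_\varepsilon}$.

For the smaller primes, induce $\bar\rho_\ell$ to a homomorphism $\pi_1(U)\to G(\FF_\ell)^d\rtimes\mf S_d$. Let $\mathcal G\subseteq G^d$ be the Zariski closure of the geometric monodromy of the Galois closure of $V\to U$. It surjects onto each simple factor. So it is a product of diagonally embedded simple groups, and is its own normalizer in $G^d$.

For large $\ell$, the elements of order $\ell$ in the geometric monodromy generate $\mathcal G(\FF_\ell)'$ \cite{Nor}. The induced representation therefore takes values in the normalizer of $\mathcal G_{\FF_\ell}$, and its image contains $\mathcal G(\FF_\ell)'$. This normalizer has neutral component $\mathcal G_{\FF_\ell}$. The map from $\pi_1(U)$ to its component group is the permutation action of the fixed cover $V\to U$. By (M1), the ramification is confined to $\ell$ and a fixed set of primes.

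So \cite[Theorem~8.3]{Zyw} applies uniformly for $\ell\geq b$, with $b$ independent of $\varepsilon$. It bounds the number of $u$ with $H(u)\leq B$ whose specialization does not contain $\mathcal G(\FF_\ell)'$ by
\[
C\ell^C\,B^{[K:\QQ](n+1/2)}\log B .
\]
The sum of these bounds over $b\leq\ell\leq C_\varepsilon(\log B)^{C_\varepsilon}$ is $o(B^{[K:\QQ](n+1)})$. If the specialization contains $\mathcal G(\FF_\ell)'$, projecting to one copy of $G$ gives the required inclusion. Hence the exceptional $u$ have upper density at most $2\varepsilon$, and $\varepsilon$ was arbitrary. \qed

\subsection{End of the proof}
Put $\Pi=\rho(\pi_1(V))$, $\Pi_g=\rho(\pi_1(V_{\Qbar}))$ and $\Pi_x=\rho_x(\Gal_{k(x)})$. Enlarge $b$, and let a superscript $\flat$ denote projection to $\prod_{\ell<b}G(\QQ_\ell)$. Since the monodromy is dense, $\Pi^\flat$ and $(\Pi^\flat)'$ are open in this product.

At these finitely many primes, the image of the induced representation of $\pi_1(U)$ has open Frattini subgroup. So Hilbert's irreducibility theorem \cite[\S\S10, 13]{Ser} shows that, for $u$ in a set of density $1$, the fiber is a single point $x$ with $\Pi_x^\flat=\Pi^\flat$. Take such a $u$ that also satisfies Proposition~\ref{P:modl}.

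Take $\ell\geq b$ and put $N_\ell=\Pi_x\cap G(\ZZ_\ell)$. The quotient by $N_\ell$ of the $\ell$-adic projection of $\Pi_x$ is also a quotient of its projection away from $\ell$. By \cite[Theorem~0.2]{LP}, the latter has no composition factor of Lie type in characteristic $\ell$, provided $b$ is large. Hence the reduction of $N_\ell$ contains $G(\FF_\ell)'$. It follows that $N_\ell\supseteq G(\ZZ_\ell)'$ \cite{Vas}. The groups $G(\ZZ_\ell)'$ are perfect, so
\[
\Pi_x'=(\Pi^\flat)'\times\prod_{\ell\geq b}G(\ZZ_\ell)'=\Pi' .
\]

The indices $[G(\ZZ_\ell):G(\ZZ_\ell)']$ are bounded, so the abelian group $\Pi/\Pi'$ has finite exponent. The group $\Pi_g$ is topologically finitely generated, so its image in $\Pi/\Pi'$ is finite. Finally, $\Pi_x\Pi_g$ has index at most $[k(x):K]=d$ in $\Pi$. Therefore
\[
[\Pi:\Pi_x]\leq d\cdot|\Pi_g\Pi'/\Pi'|,
\]
which proves Theorem~\ref{T:main}, and with it Theorem~\ref{T:general} and Corollary~\ref{C:generic}. \qed

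\begin{thebibliography}{DLLZ}
\bibitem[And]{And} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[BST]{BST} B.~Bakker, A.~N.~Shankar and J.~Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.
\bibitem[CK]{CK} A.~Cadoret and A.~Kret, \emph{Galois-generic points on Shimura varieties}, Algebra Number Theory 10 (2016).
\bibitem[Del]{Del} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem[DLLZ]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[ELV]{ELV} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).
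\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem[JKZ]{JKZ} F.~Jouve, E.~Kowalski and D.~Zywina, \emph{Splitting fields of characteristic polynomials of random elements in arithmetic groups}, Israel J. Math. 193 (2013).
\bibitem[KP]{KP} C.~Klevdal and S.~Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on adjoint Shimura varieties}, arXiv:2303.03863.
\bibitem[LP]{LP} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
\bibitem[MW]{MW} D.~Masser and G.~W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. 25 (1993).
\bibitem[Mil]{Mil} J.~S.~Milne, \emph{The action of an automorphism of $\CC$ on a Shimura variety and a special point}, Progr. Math. 35 (1983).
\bibitem[Mum]{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
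\bibitem[Nor]{Nor} M.~Nori, \emph{On subgroups of $\mathrm{GL}_n(\FF_p)$}, Invent. Math. 88 (1987).
\bibitem[PST]{PST} J.~Pila, A.~N.~Shankar and J.~Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H.~Esnault and M.~Groechenig, arXiv:2109.08788.
\bibitem[Pin]{Pin} R.~Pink, \emph{A combination of the conjectures of Mordell--Lang and Andr\'e--Oort}, Progr. Math. 235 (2005).
\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.
\bibitem[Tem]{Tem} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.
\bibitem[Vas]{Vas} A.~Vasiu, \emph{Surjectivity criteria for $p$-adic representations, I}, Pacific J. Math. 209 (2003).
\bibitem[XY]{XY} J.~Xie and Z.~Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.
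\bibitem[Zyw]{Zyw} D.~Zywina, \emph{Families of abelian varieties and large Galois images}, arXiv:1910.14174.
\end{thebibliography}
\end{document}
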